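\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{concludingremark}{Concluding remark}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\DPic}{DPic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\We}{W_{\mathrm{ext}}}
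\newcommand{\Lo}{\otimes^{L}}

\begin{document}
\title[Equivalences of deformations of Kleinian singularities]{Morita and derived equivalence of deformations of Kleinian singularities for all parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the noncommutative deformations of Kleinian singularities up to isomorphism, Morita equivalence and derived equivalence, in every type and for every parameter. We also determine their automorphism groups, Picard groups and derived Picard groups. In type $A$ this solves Hodges' Morita problem for generalized Weyl algebras with no condition on the roots, and answers a question of Shipman.
\end{abstract}

\maketitle

\section{Introduction}

Let $v\in\C[h]$ have degree $n\geq2$. The classical generalized Weyl algebra $A(v)$, studied by Bavula and by Hodges \cite{H2}, has generators $x,y,h$ and relations
\[
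[h,x]=x,\quad [h,y]=-y,\quad yx=v(h),\quad xy=v(h-1).
\]
These algebras are the cyclic case of the deformations $\cO^\lambda$ of $\C^2/\Gamma$ that Crawley-Boevey and Holland \cite{CBH} attached to a finite subgroup $\Gamma\subset SL_2(\C)$. All algebras and functors in this paper are $\C$-linear.

The isomorphism problem was solved in type $A$ by Bavula and Jordan \cite{BJ} and in type $D$ by Levy \cite{L}; see also \cite{Ca}. Hodges solved the Morita problem for $n=2$ in \cite{H1} and posed it for all $n$ in \cite{H2}. Tikaradze \cite{T1} treated generic $v$ (no two roots differ by an integer) and very generic $\lambda$. In \cite{T2} he used reduction modulo $p$ to classify the associated symplectic reflection algebras up to Morita equivalence. This covers the $\cO^\lambda$ of finite global dimension, in particular all $v$ without multiple roots. For generic $v$, Chen, A.~Eshmatov, F.~Eshmatov and Futorny \cite{CEEF} classified the domains Morita equivalent to $A(v)$ and computed $\Pic(A(v))/\Aut(A(v))$. As they point out, the equality $\Pic=\Aut$ asserted in \cite{T1} can fail; compare \cite[Section 3]{T2}.

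For polynomials with multiple roots, Shipman \cite{Sh} solved the strongly graded Morita problem and asked the following.

\begin{question}[Shipman]
Does a Morita equivalence between $A(v)$ and $A(v')$ imply the existence of a strongly graded or strongly anti-graded one?
\end{question}

Our first result removes every hypothesis on $v$.

\begin{theorem}\label{gwa}
Let $v=\prod_{i=1}^n(h-t_i)$ and $v'=\prod_{i=1}^{n'}(h-t_i')$ be arbitrary, with $n,n'\geq2$.
\begin{enumerate}
\item $A(v)$ and $A(v')$ are Morita equivalent if and only if $n=n'$ and, after renumbering the $t'_i$, there are $\epsilon=\pm1$ and $c\in\C$ for which the numbers $u_i=\epsilon t_i'+c$ have the following properties: $u_i-t_i\in\Z$ for all $i$, and
\[
\operatorname{sign}(u_i-u_j)=\operatorname{sign}(t_i-t_j)\in\{-1,0,1\}\quad\text{whenever } t_i-t_j\in\Z.
\]
\item They are derived equivalent if and only if the same holds with the displayed condition weakened to $u_i=u_j\iff t_i=t_j$.
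\item Let $B$ be a domain Morita equivalent to $A(v)$. Either $B$ is a classical generalized Weyl algebra and $\Pic(B)/\Aut(B)$ is finite, or $\Pic(B)/\Aut(B)$ is uncountable.
\end{enumerate}
\end{theorem}

The condition in (1) is the one Shipman obtained in the graded and anti-graded settings, so his question has a positive answer. The polynomials $h^2(h-1)(h-\frac13)$ and $h(h-1)^2(h-\frac13)$ give algebras that are derived equivalent but not Morita equivalent.

Now let $\Gamma\neq1$ be arbitrary. Let $Q$ be its McKay graph, with vertex set $I$, trivial vertex $0$ and minimal imaginary root $\delta$. The algebra $\cO^\lambda$, $\lambda\in\C^I$, is noncommutative exactly when $\lambda\cdot\delta\neq0$, and it does not change when $\lambda$ is rescaled. \emph{We therefore always assume $\lambda\cdot\delta=1$.} The roots $\alpha$ with $\lambda\cdot\alpha=0$ form a finite root system $\Phi_\lambda$. Let $\Sigma_\lambda$ be its base of positive roots, and put
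\[
J_\lambda=\{\alpha\in\Sigma_\lambda:\ \alpha_0=0\}.
\]
Let $\We$ be generated by the affine Weyl group and $\Aut(Q)$. Let $W_0\subset\We$ be the subgroup preserving the coordinate $\alpha_0$; it is the automorphism group of the finite root system. For cyclic $\Gamma$, let $G\subset\Aut(A(v))$ be generated by all $\exp(c\ad x^k)$, $\exp(c\ad y^k)$ and the scalings $(x,y,h)\mapsto(tx,t^{-1}y,h)$. For noncyclic $\Gamma$, put $G=1$.

\begin{theorem}\label{main}
If $\cO^\lambda(\Gamma)$ and $\cO^{\lambda'}(\Gamma')$ are derived equivalent, then $\Gamma$ and $\Gamma'$ are conjugate. For $\Gamma=\Gamma'$ and arbitrary $\lambda,\lambda'$ the following hold.
\begin{enumerate}
\item $\cO^\lambda\cong\cO^{\lambda'}$ if and only if $\lambda'\in W_0\lambda$.
\item $\cO^\lambda$ and $\cO^{\lambda'}$ are Morita equivalent if and only if some $w\in\We$ satisfies $w\lambda=\lambda'$, $w\Sigma_\lambda=\Sigma_{\lambda'}$ and $wJ_\lambda=J_{\lambda'}$.
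\item They are derived equivalent if and only if some $w\in\We$ satisfies $w\lambda=\lambda'$ and $wJ_\lambda=J_{\lambda'}$.
\item Let $\Omega_\lambda$ be the group of all $w$ as in \textup{(2)} with $\lambda'=\lambda$. It embeds in $\Aut(Q)$, and there is an exact sequence
\[
1\to G\to\Pic(\cO^\lambda)\to\Omega_\lambda\to1.
\]
The subgroup $\Aut(\cO^\lambda)$ is the preimage of $\Omega_\lambda\cap W_0$.
\end{enumerate}
\end{theorem}

Theorem \ref{dpic} computes the derived Picard group as well. By (4), Picard groups are finite in types $D$ and $E$, and trivial in type $E_8$. For the invariants of $\Gamma$ in the Weyl algebra we have $\lambda=\delta/|\Gamma|$ and $\Omega_\lambda=\Aut(Q)$. So for the quaternion group $\Pic=S_4$ and $\Aut=S_3$. To our knowledge (1) is new in type $E$, (2) is new in infinite global dimension apart from Hodges' case $n=2$, and (3) is new. Part (4) extends the result of \cite{CEEF} from generic parameters in type $A$ to all parameters and types.

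The proofs use neither positive characteristic nor quiver varieties. The key step is Theorem \ref{rigid}, which recovers the filtration of $\cO^\lambda$ from its Morita class, up to $G$. Its cyclic case adapts the method of Dixmier \cite{Di} and Makar-Limanov \cite{ML}, and valuations constrained by a bracket are used in a similar spirit in \cite{HTWZ}. Section \ref{ideals} is inspired by Stafford's theorem \cite{S} and by the invariant of Letzter and Makar-Limanov \cite{LM}, which compares $\gr\End(M)$ with $\gr A$ for an ideal $M$ of the Weyl algebra $A$. The use of traces goes back to Hodges, and the action on $K_0$ is central in \cite{T2}. In Section \ref{derived} we shorten complexes by spherical twists, as Hara and Wemyss \cite{HW} do in a geometric setting.

\section{Deformations of Kleinian singularities and reflection functors}

Put $S=\C[X,Y]$ and $R=S^\Gamma$. Let $V_i$, $i\in I$, be the irreducible representations, so $\delta_i=\dim V_i$. Let $z_\lambda\in Z(\C\Gamma)$ have trace $\lambda_i$ on $V_i$, and let $e\in\C\Gamma$ be the averaging idempotent. We write
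\[
H=H^\lambda=(\C\langle X,Y\rangle\#\Gamma)/(YX-XY-z_\lambda),\qquad A=\cO^\lambda=eHe.
\]

Roots and dimension vectors lie in $\Z^I$ with basis $\varepsilon_i$ and form $(\alpha,\beta)=C\alpha\cdot\beta$, where $C$ is the Cartan matrix of $Q$. Parameters and $K_0$-classes lie in the dual space, with basis $\omega_i$, on which $\We$ acts contragrediently. The lattice $\Lambda=C\Z^I$ with $|C\beta|^2=(\beta,\beta)$ is the finite root lattice. The group $W_0$ is the stabilizer of $\omega_0$, and it restricts to the full isometry group of $\Lambda$.

We use the following facts from \cite{CBH} and \cite[Section 1]{EG}.
\begin{enumerate}
\item[(F1)] For the standard degree $\deg X=\deg Y=1$ we have $\gr H=S\#\Gamma$ and $\gr A=R$. The algebra $H$ is prime Noetherian of global dimension at most $2$, and $A$ is a Noetherian domain. Commutators in $A$ lower degree by $2$ and induce on $R$ the bracket with $\{Y,X\}=1/|\Gamma|$.
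\item[(F2)] The $A$-modules $He$ and $eH$ are finitely generated and dual to each other, and $H=\End_A(eH)^{op}$. The algebra $(S\#\Gamma)/(e)$ is finite dimensional, and so is every proper quotient of $A$ or $H$.
\item[(F3)] $H$ is Morita equivalent to the deformed preprojective algebra $\Pi^\lambda(Q)$. The modules $H\otimes_\Gamma V_i$ correspond to the vertex projectives, and their classes $\omega_i$ form a basis of $K_0(H)$. For $P$ finitely generated projective, the $A$-module $eP$ has rank $[P]\cdot\delta$. If $N$ has dimension vector $\beta$, then $\dim\Hom(P,N)=[P]\cdot\beta$.
\item[(F4)] There is one finite dimensional simple $H$-module $L_\alpha$ of dimension vector $\alpha$ for each $\alpha\in\Sigma_\lambda$, and there are no others.
\item[(F5)] If $\lambda_j\neq0$, the reflection functor at $j$ is a Morita equivalence from $H^\lambda$ to $H^{s_j\lambda}$. Each $\pi\in\Aut(Q)$ gives one from $H^\lambda$ to $H^{\pi\lambda}$.
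\end{enumerate}

We call composites of the functors in (F5) \emph{standard}, and write $[F]$ for the map that a functor $F$ induces on $K_0$. The reflection functor at $j$ replaces the $j$-th component of a module by a natural complement to it in the sum of the neighbouring components. Hence it induces $s_j$ on $K_0$. Similarly $\pi$ induces $\pi$.

\begin{lemma}\label{standard}
\begin{enumerate}
\item If $w\in\We$ sends $\Sigma_\lambda$ to positive roots, there is a standard equivalence $E$ from $H^\lambda$ to $H^{w\lambda}$ with $[E]=w$.
\item Let $c\in K_0(H)$ satisfy $c\cdot\delta=1$ and $c\cdot\alpha\geq0$ for all $\alpha\in\Sigma_\lambda$. Then $[E]c=\omega_0$ for some standard equivalence $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda_j\neq0$, then $s_j\Sigma_\lambda=\Sigma_{s_j\lambda}$, because $s_j$ permutes the positive roots other than $\varepsilon_j$.

(1) If $w\notin\Aut(Q)$, choose $j$ with $w\varepsilon_j<0$. Then $\varepsilon_j\notin\Sigma_\lambda$, so $\lambda_j\neq0$. Apply induction on length to $ws_j$ and $s_j\lambda$.

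(2) Since $c\cdot\delta=1$, only finitely many positive roots pair negatively with $c$. If $c_j<0$, then $\lambda_j\neq0$. Reflecting at $j$ preserves the hypotheses and lowers the number of such roots. We end with $c\geq0$, so $c=\omega_i$ with $\delta_i=1$. An automorphism of $Q$ takes $i$ to $0$.
\end{proof}

\begin{lemma}\label{extend}
The functor $P\mapsto eP$ is an equivalence from finitely generated projective $H$-modules to kernels of maps between finitely generated projective $A$-modules. Consequently, Morita equivalences from $\cO^\lambda$ to $\cO^{\lambda'}$ correspond bijectively, up to isomorphism, to the Morita equivalences from $H^\lambda$ to $H^{\lambda'}$ that take $\{L_\alpha:\alpha\in J_\lambda\}$ onto $\{L_\alpha:\alpha\in J_{\lambda'}\}$.
\end{lemma}

\begin{proof}
By (F2) the functor is fully faithful, and $eP$, being the dual of a finitely generated module, is such a kernel. Given $0\to M\to A^k\to A^l$, the module $P=\Hom_A(eH,M)$ is the kernel of a map $(He)^k\to(He)^l$. It is projective by (F1), and $eP=M$.

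So every Morita equivalence of the algebras $\cO$ extends uniquely to the algebras $H$. An equivalence $F$ arises in this way exactly when $F(H^\lambda e)$ and $H^{\lambda'}e$ generate the same additive category, that is, when they have the same simple quotients. The simple modules that are not quotients of $He$ are those killed by $e$. By (F2) and (F4) these are the $L_\alpha$ with $\alpha\in J_\lambda$.
\end{proof}

The next lemma is stated for very generic $\lambda$ in \cite{T1}. We need it for all $\lambda$.

\begin{lemma}\label{trace}
The Hattori--Stallings trace $K_0(H)\otimes\C\to H/[H,H]$ has kernel $\C\lambda$.
\end{lemma}

\begin{proof}
The trace of $\lambda$ is the class of the commutator $z_\lambda$, which is zero. For the converse, let $\mathcal H$ be the universal algebra $H^\mu$ over the coordinate ring $K$ of the hyperplane $\mu\cdot\delta=1$.

We claim that $\mathcal H=K\Gamma+[\mathcal H,\mathcal H]$. Work modulo commutators and terms of degree less than $m$, where $m\geq1$. For $\gamma\neq1$, $\ell\in S_1$ and $f\in S_{m-1}$, we have $[\ell,f\gamma]\equiv(\ell-\gamma(\ell))f\gamma$. Since $\gamma$ has no eigenvalue $1$, this gives $S_m\gamma\equiv0$. The coefficient of $1$ in $z_\mu$ is $1/|\Gamma|$. Hence for $f\in S_m$,
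\[
0\equiv[Y,Xf]-[X,Yf]\equiv\frac{\partial_X(Xf)+\partial_Y(Yf)}{|\Gamma|}=\frac{m+2}{|\Gamma|}f.
\]
The claim follows by induction on $m$.

Thus $\mathcal H/[\mathcal H,\mathcal H]=K^I/\mathcal K$ for a submodule $\mathcal K$, and the kernel in the lemma is $\{a(\lambda):a\in\mathcal K\}$. Let $a\in\mathcal K$ and $\mu\in\Z^I$ with $\mu\cdot\delta=1$. Taking traces on $L_\alpha$ gives $a(\mu)\cdot\alpha=0$ for $\alpha\in\Sigma_\mu$. These roots span $\mu^\perp$, because $\beta-(\mu\cdot\beta)\delta\in\Phi_\mu$ for every real root $\beta$. So $a(\mu)\in\C\mu$. Such $\mu$ are Zariski dense in the hyperplane, so $a(\lambda)\in\C\lambda$.
\end{proof}

Finally, let $\Gamma$ be the diagonal cyclic group of order $n$. A direct computation with $x=X^ne$, $y=Y^ne$ and $h=XYe$ shows, after a shift of $h$, that $\cO^\lambda=A(\prod(h-t_i))$, where
\begin{equation}\label{dict}
\lambda_k=t_k-t_{k+1}\quad(0<k<n),\qquad\lambda_0=1-t_1+t_n.
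\end{equation}
Here $\deg x=\deg y=n$ and $\deg h=2$. The generators of $G$ extend to automorphisms of $H$ that fix $\Gamma$: use $\exp(c\ad X^{nk})$, $\exp(c\ad Y^{nk})$ and the diagonal torus. Hence $G$ acts trivially on $K_0(H)$.

\section{The valuation approach}

Let $D$ be the skew field of fractions of $A$. A \emph{degree function} is a map $d:D\to\mathbb Q\cup\{-\infty\}$ such that $-d$ is a valuation trivial on $\C$. The standard degree extends uniquely to one. The \emph{drop} of $d$ is the infimum of $d(f)+d(g)-d([f,g])$ over nonzero $f,g$. It can be computed on $A$, by the Leibniz rule and the identity $[f,g^{-1}]=-g^{-1}[f,g]g^{-1}$.

A \emph{weighted degree} with weights $a,b\in\mathbb Q_{>0}$ is a degree function of one of two kinds. The first is $\rho\deg$, with $a=b=\rho$. The second, for cyclic $\Gamma$, gives $x,y,h$ the degrees $na,nb,a+b$, and gives a combination of the basis monomials $x^ih^j$, $y^ih^j$ the largest degree that occurs. In both cases the associated graded algebra of $A$ is $R$, graded so that $X,Y$ have degrees $a,b$. The drop is $a+b$, and the induced bracket is that of (F1).

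Subalgebras $B,B'\subset D$ are \emph{equivalent} if $c_1B'c_2\subset B$ and $c_3Bc_4\subset B'$ for some nonzero $c_i\in D$. A Noetherian subalgebra equivalent to $A$ again has $D$ as its skew field of fractions.

\begin{lemma}\label{transfer}
Let $B,B'$ be equivalent, and let $d,d'$ be degree functions.
\begin{enumerate}
\item If $d\leq d'$ on $B$, then $d\leq d'$ on $B'$.
\item If $\gr_dD$ is commutative and $\gr_dB$ is Noetherian and normal, then $\gr_dB'\subset\gr_dB$.
\item If each $\{f\in B:d(f)\leq m\}$ is finite dimensional, then $d>0$ on $B'\setminus\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\in B'$ we have $c_1f^kc_2\in B$ for all $k$. Letting $k\to\infty$ gives (1). The leading symbol of $f$ is almost integral over $\gr_dB$, which gives (2). In (3), if $d(f)\leq0$ then $c_1\C[f]c_2$ is finite dimensional, so $f\in\C$.
\end{proof}

\begin{lemma}\label{key}
Let $d_0$ be a weighted degree with weights $a,b$ and symbol map $\sigma$. Let $d\neq d_0$ be a degree function of drop $2$, with $d\leq d_0$ on $A$ and with equality at some nonscalar element of $A$. Then there is a homogeneous height one prime $\fp\subset R$ such that, for nonzero $f\in A$, we have $\sigma(f)\in\fp$ if and only if $d(f)<d_0(f)$. Moreover $a+b>2$, and
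\begin{equation}\label{estimate}
d_0(f)-d(f)\leq(a+b-2)\ord_\fp\sigma(f)
\end{equation}
for every nonzero $f$ in $A$ or in a subalgebra equivalent to $A$.
\end{lemma}

\begin{proof}
Let $\fp$ be the kernel of the natural map $R=\gr_{d_0}A\to\gr_dA$. It is a homogeneous prime, because the target is a domain. By hypothesis it is neither $0$ nor $R_{>0}$, so it has height one.

The bracket is symplectic away from the vertex, so $\fp$ is not a Poisson ideal. Choose $g\in A$ such that $\partial=\{\sigma(g),\cdot\}$ does not preserve $\fp$. Then $\partial$ takes a uniformizer of $R_\fp$ to a unit, so it lowers every positive value of $\ord_\fp$ by exactly one.

Let $f\in A$ and $m=\ord_\fp\sigma(f)$. The element $f_m=(\ad g)^mf$ has symbol $\partial^m\sigma(f)\notin\fp$. Therefore
\[
d_0(f)+m(d_0(g)-a-b)=d_0(f_m)=d(f_m)\leq d(f)+m(d_0(g)-2).
\]
This is \eqref{estimate}, and it forces $a+b>2$. For $f$ in an equivalent subalgebra, apply \eqref{estimate} to $c_1f^kc_2\in A$ and let $k\to\infty$.
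\end{proof}

\begin{theorem}\label{rigid}
Let $A'\cong\cO^{\lambda'}(\Gamma')$ be a subalgebra of $D$ equivalent to $A$, and let $d$ be its standard degree. Then $d\circ g=\deg$ for some $g\in G$, and $\gr_dA=\gr_dA'$.
\end{theorem}

\begin{proof}
The second assertion follows from the first by Lemma \ref{transfer}(2), applied in both directions. By Lemma \ref{transfer}(3), $d$ takes positive integer values on $A\setminus\C$.

\emph{Step 1: if $d\neq\deg$, then $\Gamma$ and $\Gamma'$ are cyclic.} Lift homogeneous generators of $R$ to elements $f_i\in A$, and let $\rho=\max d(f_i)/\deg f_i$. Then $d\leq\rho\deg$ on $A$, with equality at some $f_i$. If $d=\rho\deg$, comparing drops gives $\rho=1$. Otherwise Lemma \ref{key} gives $\rho>1$. Thus $d\leq\deg$ on $A$ implies $d=\deg$. By Lemma \ref{transfer}(1) and the symmetry between $A$ and $A'$, the inequality $d\geq\deg$ on $A$ also implies $d=\deg$.

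Suppose $d\neq\deg$. The prime $\fp$ of Lemma \ref{key} defines the image of a line in $\C^2$. If $\Gamma$ is not cyclic, it does not preserve this line. An invariant that vanishes to order $m$ along $\fp$ then vanishes to order $m$ on at least two lines, so its degree is at least $2m$. Now \eqref{estimate} gives
\[
d(f)\geq\rho\deg f-(2\rho-2)\tfrac12\deg f=\deg f\qquad(f\in A),
\]
a contradiction. So $\Gamma$ is cyclic, and by symmetry so is $\Gamma'$.

\emph{Step 2: the cyclic case.} Replacing $A'$ by a $G$-translate, we may assume that $d(h)\leq d(g(h))$ for all $g\in G$. Suppose that $d\neq\deg$. By Step 1, $A'=A(v')$, with generators $x',y',h'$ and $\deg v'=n'$. Put $a=d(x)/n$ and $b=d(y)/n$, and assume by symmetry that $a\geq b$. The relation $yx=v(h)$ gives $d(h)=a+b$. Let $d_0$ be the weighted degree on $A$ with weights $a,b$. Then $d\leq d_0$ on $A$, with equality at $x,y,h$.

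If $d=d_0$, then $a+b=2$, and $\gr_dA=\gr_dA'$ by Lemma \ref{transfer}(2). The degrees of minimal generators give an equality of multisets $\{na,nb,2\}=\{n',n',2\}$. So $a=b=1$ and $d=\deg$, contrary to assumption.

Hence Lemma \ref{key} applies. Since $\fp$ contains neither $X^n$ nor $Y^n$, we have
\[
\fp=R\cap(X^q-\kappa Y^p),\qquad\kappa\neq0,\quad a/b=p/q\ \text{in lowest terms}.
\]
By Lemma \ref{transfer}(1), $d\leq d_0$ on $A'$. If equality held at $x'$ and $y'$, it would hold at $h'$, since $y'x'=v'(h')$. This would give $d_0\leq d$ on $A'$, and so $d=d_0$. Thus $d(f)<d_0(f)$ for some $f\in\{x',y'\}$. By \eqref{estimate}, $u=\sigma(f)$ lies in $\fp$.

Since $\ad f$ is locally nilpotent on $A'$, the derivation $\partial=\{u,\cdot\}$ is locally nilpotent on $\gr_{d_0}A'$. By equivalence, there is $c\neq0$ with $cr^k\in\gr_{d_0}A'$ for all homogeneous $r\in R$ and all $k\geq0$. So $e^{t\partial}(c)\,e^{t\partial}(r)^k$ is a polynomial in $t$ for every $k$, which forces $e^{t\partial}(r)$ to be a polynomial. Thus $\partial$ is locally nilpotent on $R$.

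In characteristic zero, a derivation of a domain that is locally nilpotent on a subring over which the domain is integral is itself locally nilpotent \cite{V}. So $\partial$ is locally nilpotent on $S$. By Rentschler's theorem \cite{Re}, its kernel is $\C[\xi]$ for a coordinate $\xi$ of $S$, and we may assume $\xi(0)=0$. Now $u\in\C[\xi]$, and every irreducible factor of $u$ is weighted homogeneous and so vanishes at $0$. Hence $u$ is a scalar multiple of a power of $\xi$.

It follows that $X^q-\kappa Y^p$ is a coordinate and is $\Gamma$-semi-invariant. The first property gives $q=1$, and the second gives $p+1=kn$ for an integer $k$. The element $h-\kappa y^k$ therefore has symbol $Y(X-\kappa Y^p)\in\fp$, so $d(h-\kappa y^k)<a+b=d(h)$. But $h-\kappa y^k=\exp(-\frac\kappa k\ad y^k)(h)$. This contradicts the minimality of $d(h)$.
\end{proof}

In particular, every isomorphism $\cO^\lambda(\Gamma)\to\cO^{\lambda'}(\Gamma')$ preserves the standard degree after composition with an element of $G$.

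\section{Ideals whose endomorphism ring is again a deformation}\label{ideals}

Call a finitely generated projective $H$-module $P$ \emph{special} if $\End_H(P)^{op}$ is isomorphic to some $\cO^\mu(\Gamma')$. This property is preserved by Morita equivalences. Since $\End_H(P)=\End_A(eP)$ is then a domain, $eP$ has rank one.

Identify $M=eP$ with a left ideal of $A$. Then $P=\Hom_A(eH,M)\subset He$, and
\[
\End_H(P)^{op}=B:=\{b\in D: Mb\subset M\}.
\]
For $0\neq m\in M$ we have $mB\subset A$ and $Am\subset B$, so $B$ is equivalent to $A$. Theorem \ref{rigid}, with the two algebras interchanged, gives $\gr B=R$ for the standard degree of $A$.

Give $P$ the filtration induced from $He$. Then $\gr P$ is a homogeneous $\Gamma$-stable ideal of $S=\gr He$. Let $f$ be its greatest common divisor, a semi-invariant with character $\chi$. The module $N=fS/\gr P$ is finite dimensional; let $\beta$ be its dimension vector. We have $\gr M=(\gr P)^\Gamma$, and $S\gr M$ has finite codimension in $\gr P$ by (F2). Hence $f$ is also the greatest common divisor of $\gr M$, and $\beta_0=\dim (fS)^\Gamma/\gr M$. So \emph{$\chi$ and $\beta_0$ depend only on $\gr M$.}

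The ideal $\gr P$ has projective dimension at most one. Lifting a resolution of it, we get graded $\Gamma$-modules $U_0,U_1$ and an exact sequence
\begin{equation}\label{res}
0\to H\otimes_\Gamma U_1\to H\otimes_\Gamma U_0\to P\to0
\end{equation}
whose associated graded sequence is exact. Identify $K_0(H)$ and $K_0(S\#\Gamma)$ with the representation ring of $\Gamma$. Then $[P]=[\gr P]$, and the Koszul resolution gives $[N]=C\beta$. Thus $[P]=[\chi]-C\beta$. The determinant of virtual representations is trivial on $\Lambda$, because $\Gamma\subset SL_2$. Hence $\chi=\det[P]$, and $\chi$ is trivial exactly when $[P]\in\omega_0+\Lambda$.

\begin{lemma}\label{colength}
If $P$ is special and $[P]\in\omega_0+\Lambda$, then $|[P]-\omega_0|^2=2\beta_0$. If $P$ is special and $[P]=\omega_0$, then $P\cong He$.
\end{lemma}

\begin{proof}
All $\Hom$ and $\Ext$ groups of graded modules below are taken over $S\#\Gamma$. Applying $\Hom_H(-,P)$ to \eqref{res} gives a filtered map
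\[
\psi:\Hom_\Gamma(U_0,P)\to\Hom_\Gamma(U_1,P),
\]
which is surjective because $P$ is projective. The kernel of $\gr\psi$ is $\End(\gr P)=R$, and its cokernel is $\Ext^1(\gr P,\gr P)$.

Let $b\in B$, and write $bs=a$ with $a,s\in A$. Then $(pb)s=pa$ for all $p\in P$, because this holds on $eP$. So $b$ is a filtered endomorphism of $P$ that acts on $\gr P$ by its symbol. Since $\gr B=R$, every homogeneous element of $\ker\gr\psi$ lifts to $\ker\psi$. It follows that a preimage of least degree of any element under $\psi$ has the same degree as that element. Hence $\gr\psi$ is surjective, and $\Ext^1(\gr P,\gr P)=0$.

Both $\Hom(\gr P,\gr P)$ and $\Hom(\gr P,fS)$ equal $R$. The long exact sequence now gives $\Hom(\gr P,N)=0$. On the other hand, Serre duality gives
\[
\Ext^1(\gr P,N)\cong\Ext^2(N,N)\cong\End(N)^*.
\]
As $\chi$ is trivial, $N$ is a quotient of $S$, so $\End(N)\cong N^\Gamma$ has dimension $\beta_0$. Computing the Euler characteristic from \eqref{res}, we get
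\[
-\beta_0=[P]\cdot\beta=\beta_0-(\beta,\beta).
\]
This is the first assertion.

If $[P]=\omega_0$, then $\beta_0=0$. So the invariant $f$ lies in $\gr P$, and $\gr P=fS$. A lift of $f$ to $eP$ defines an isomorphism $He\to P$.
\end{proof}

\begin{theorem}\label{special}
A finitely generated projective $H$-module $P$ is special if and only if a standard equivalence takes it to some $H^\mu e$.
\end{theorem}

\begin{proof}
Let $P$ be special. Then $[P]\cdot\delta=1$ and $[P]\cdot\alpha=\dim\Hom(P,L_\alpha)\geq0$ for $\alpha\in\Sigma_\lambda$. By Lemma \ref{standard}(2), a standard equivalence takes $P$ to a special module of class $\omega_0$. Now apply Lemma \ref{colength}. The converse is clear.
\end{proof}

\section{Proof of the Morita classification}

The first assertion below, for $\Gamma=\Gamma'$, is the rank one case of the result of \cite{T2}. The proof given here is different.

\begin{theorem}\label{groupoid}
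Let $F$ be a Morita equivalence from $H^\lambda(\Gamma)$ to $H^{\lambda'}(\Gamma')$. Then $\Gamma$ and $\Gamma'$ are conjugate, and for $\Gamma=\Gamma'$ we have
\[
[F]\in\We,\qquad[F]\lambda=\lambda',\qquad[F]\Sigma_\lambda=\Sigma_{\lambda'}.
\]
If $\lambda=\lambda'$ and $[F]=1$, then $F$ is induced by an element of $G$.
\end{theorem}

\begin{proof}
The module $F(He)$ is special. By Theorem \ref{special} we may compose $F$ with a standard equivalence and assume $F(He)\cong H^{\lambda'}e$. By Lemma \ref{extend}, $F$ is then induced by an isomorphism $\phi:\cO^\lambda\to\cO^{\lambda'}$. By Theorem \ref{rigid} we may assume that $\phi$ preserves degree.

The graded Poisson isomorphism $\gr\phi$ lifts to the universal covers $\C^2\setminus\{0\}$ of the smooth loci. The lift extends over $0$ and commutes with dilations, so it is a linear map $\nu$ conjugating $\Gamma$ to $\Gamma'$. It preserves the bracket, so $\nu\in SL_2$. Take $\Gamma=\Gamma'$. The map $\nu$ induces an isomorphism between algebras $H$, acting on parameters and on $K_0$ by one and the same element of $\Aut(Q)\cap W_0$. So we may assume $\gr\phi=\mathrm{id}$.

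Put $w=[F]$, so that $w\omega_0=\omega_0$. Consider the monoid
\[
\Xi=\{\xi\in\Lambda:\ \xi\cdot\alpha\geq0\text{ for all }\alpha\in\Sigma_\lambda\}.
\]
Since $\lambda\cdot\delta=1$, the set $\Sigma_\lambda$ is linearly independent modulo $\delta$. Hence $\Xi$ is the set of lattice points of a cone with nonempty interior, and it generates $\Lambda$.

By Lemma \ref{standard}(2), for each $\xi\in\Xi$ there is a special $P$ with $[P]=\omega_0+\xi$. If $eP=M\subset A$, then $eF(P)\cong\phi(M)$ and $\gr\phi(M)=\gr M$. So $P$ and $F(P)$ have the same $\chi$ and $\beta_0$. By Lemma \ref{colength}, $w\xi\in\Lambda$ and $|w\xi|^2=|\xi|^2$. Since $\Xi$ is closed under addition and generates $\Lambda$, polarization shows that $w$ is an isometry of $\Lambda$. As $\omega_0$ and $\Lambda$ span $\C^I$, we get $w\in W_0$.

Morita equivalences commute with Hattori--Stallings traces, so $w\lambda\in\C\lambda'$ by Lemma \ref{trace}. Pairing with $\delta$ gives $w\lambda=\lambda'$. By (F3), $F(L_\alpha)$ has dimension vector $w\alpha$, so $w\Sigma_\lambda=\Sigma_{\lambda'}$.

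Now let $\lambda=\lambda'$ and $[F]=1$. By Lemma \ref{colength}, $F(He)\cong He$. As above, modulo $G$ the functor $F$ comes from a degree preserving automorphism $\phi$, and $\gr\phi$ is induced by some $\nu$ in the normalizer $N(\Gamma)\subset SL_2$. For a special module $P$, the character $\det[F(P)]$ is the $\nu$-translate of $\det[P]$, by its description through the greatest common divisor of $\gr M$. Every character of $\Gamma$ occurs as $\det[P]$, since $H\otimes_\Gamma V_i$ is special when $\delta_i=1$. So $\nu$ fixes all characters.

For noncyclic $\Gamma$, the group $N(\Gamma)/\Gamma$ is $S_3$ in type $D_4$, has order $2$ in types $D_{k}$ $(k>4)$ and $E_6$, and is trivial in types $E_7$ and $E_8$. In each case it acts faithfully on characters, so $\nu\in\Gamma$. For cyclic $\Gamma$ of order at least $3$, $\nu$ is diagonal and so is induced by a scaling in $G$. For $|\Gamma|=2$, the automorphisms $\exp(c\ad x)$ and $\exp(c\ad y)$ preserve degree and induce generators of $SL_2$.

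In all cases we may therefore assume $\gr\phi=\mathrm{id}$. If $\phi\neq\mathrm{id}$, the leading term of $\phi-\mathrm{id}$ is a nonzero derivation of $R$ of negative degree. It lifts to a nonzero constant $\Gamma$-invariant vector field on $\C^2$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1), (2) and (4)]
Lemmas \ref{standard}(1) and \ref{extend} and Theorem \ref{groupoid} give (2). They also give the exact sequence in (4), since $G$ embeds in $\Pic(A)$ because $A^\times=\C^*$. An equivalence $F$ comes from an algebra isomorphism exactly when $F(He)\cong H^{\lambda'}e$. By Lemma \ref{colength} this means $[F]\in W_0$. This proves the statement about $\Aut$ and the necessity in (1).

Conversely, let $\lambda'=w\lambda$ with $w\in W_0$. The set $J_\lambda$ is a base of $\{\alpha\in\Phi_\lambda:\alpha_0=0\}$, and the Weyl group $W(J_\lambda)$ of this root system fixes $\lambda$ and $\omega_0$. Multiplying $w$ by an element of $W(J_\lambda)$, we may assume that $wJ_\lambda$ consists of positive roots. Then so does $w\Sigma_\lambda$, and Lemma \ref{standard}(1) provides the required equivalence.

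The stabilizer of $\lambda$ in the affine Weyl group is generated by reflections, as one sees by stabilizing first $\operatorname{Re}\lambda$ and then $\operatorname{Im}\lambda$. So it equals $W(\Phi_\lambda)$, which meets $\Omega_\lambda$ trivially. Hence $\Omega_\lambda$ embeds in $\Aut(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gwa}(1) and (3)]
In the coordinates \eqref{dict}, $\We$ acts on $t\in\C^n/\C(1,\dots,1)$ by permutations, integer translations and $t\mapsto-t$. The real roots are the affine functions $t_i-t_j+m$, with $\alpha_0=m$. Thus $\Phi_\lambda$ is indexed by the pairs $i\neq j$ with $t_j-t_i\in\Z$, and $\alpha_0=t_j-t_i$. Up to multiplying $w$ by an element of $W(J_\lambda)$, the condition in Theorem \ref{main}(2) says that $w\lambda=\lambda'$ and that $w$ preserves the sign of $\alpha_0$ on $\Phi_\lambda$. This is (1).

For (3), write $A=A(v)$ and $B=\{b\in D:Mb\subset M\}$, where the left ideal $M\subset A$ is a projective generator. The set $\Pic(B)/\Aut(B)$ is in bijection with the $\Pic(A)$-orbit of the isomorphism class of $M$; see \cite[Section 5]{T1}. If $B$ is a generalized Weyl algebra, this set is finite by Theorem \ref{main}(4). Suppose that it is countable. Then each of the three groups $\exp(\C\ad x)$, $\exp(\C\ad y)$ and the group of scalings contains an element $g$ of infinite order with $g(M)=Mc$ for some $c\in D^\times$. Put $\theta(m)=g(m)c^{-1}$. This is a bijection of $M$ with $\theta(am)=g(a)\theta(m)$.

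We claim that for each $f\in\{x,y,h\}$ there is a locally finite operator $\eta$ on $M$ with
\[
\eta(am)=[f,a]m+a\eta(m)\qquad(a\in A,\ m\in M).
\]
Let $g=\exp(t\ad y)$. Choose a weighted degree $d_0$ whose first weight exceeds $n-1$ times the second. Then $\ad y$ strictly lowers $d_0$, so $g$ induces the identity on $\gr_{d_0}A$. The bijection $\theta$ shifts $d_0$ by a constant. This constant is $0$, because $d_0$ attains a minimum on $M\setminus\{0\}$. On the finite dimensional components of $\gr_{d_0}M$, the map $\theta$ is multiplication by the symbol of $c^{-1}$, which must therefore be a scalar. After rescaling $c$, the map $\theta$ is locally unipotent, and we take $\eta=t^{-1}\log\theta$. The case $f=x$ is symmetric.

If $g$ is the scaling by $t$, the same argument shows that $\theta$ preserves $\deg$, so it is locally finite. Choose a function $\ell:\C^*\to\C$ with $\ell(t\mu)=\ell(\mu)+1$, and let $\eta$ act by $\ell(\mu)$ on the generalized $\mu$-eigenspace of $\theta$. This proves the claim for $f=h$.

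The map $m\mapsto fm-\eta(m)$ is $A$-linear, so $\eta(m)=fm-mb$ for some $b\in B$. If $b$ and $f$ had different standard symbols, $\eta$ would raise the degree of every nonzero element, contradicting local finiteness. So $\gr B$ contains the symbols of $x,y,h$. By Lemma \ref{transfer}(2), $\gr B=R$.

Choose $h_1\in B$ with the same symbol as $h$. Then $\ad h_1$ preserves the filtration, and the graded spaces of its generalized eigenspaces $B_k$ are the weight spaces of $R$. In particular $B_0=\C[h_1]$, and nonzero elements $x_1\in B_1$, $y_1\in B_{-1}$ of least degree are eigenvectors. We get $y_1x_1=v'(h_1)$ with $\deg v'=n$, and then $x_1y_1=v'(h_1-1)$. The resulting map $A(v')\to B$ is an isomorphism on associated graded algebras, hence an isomorphism.
\end{proof}

\section{Derived equivalences}\label{derived}

By \cite{Ri}, two algebras are derived equivalent exactly when there is a two-sided tilting complex between them. The group of such complexes over an algebra $B$ is $\DPic(B)$. For a perfect complex $T$ of $H$-modules, put $T^\vee=\RHom_H(T,H)$.

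We use the following results of Crawley-Boevey and Kimura \cite[Section 1]{CK}. The algebra $H$ is $2$-Calabi--Yau, and the modules $L_\alpha$ are rigid. Each annihilator $\fa_\alpha=\operatorname{Ann}L_\alpha$ is a tilting ideal with endomorphism ring $H$, and these ideals satisfy the braid relations of $\Sigma_\lambda$. Thus $L_\alpha^\vee=L_\alpha^*[-2]$, and $\tau_\alpha=\fa_\alpha\Lo-$ is an autoequivalence with a triangle
\begin{equation}\label{twist}
\tau_\alpha T\to T\to L_\alpha\otimes\RHom(T,L_\alpha)^*.
\end{equation}
So $\tau_\alpha$ is the inverse spherical twist along $L_\alpha$. It satisfies $[\tau_\alpha]=s_\alpha$ and $\tau_\alpha L_\alpha\cong L_\alpha[1]$. The next lemma is a standard part of this theory.

\begin{lemma}\label{ideal}
The product of the $\tau_\alpha$ along a reduced word for $u\in W(\Phi_\lambda)$ is $U\Lo-$ for an ideal $U$. For $\alpha\in\Sigma_\lambda$, we have $\Hom(U,L_\alpha)\neq0$ if and only if $u^{-1}\alpha>0$. If $\alpha$ and $u\alpha$ both lie in $\Sigma_\lambda$, then $U\Lo L_\alpha\cong L_{u\alpha}$.
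\end{lemma}

\begin{proof}
Assume the first assertion for $u$. Then $U$ has projective dimension at most one, and $\Ext^1(U,U)=0$. If $L_\alpha$ is a quotient of $U$, it follows that $\Ext^1(U,L_\alpha)=0$. So $\RHom(U,L_\alpha)$ is concentrated in degree $0$ or in degree $1$. Its signed dimension vector is $u^{-1}\alpha$. This gives the second assertion, and also the third, since $L_\alpha$ is the only module of dimension vector $\alpha\in\Sigma_\lambda$. If $u^{-1}\alpha>0$, then \eqref{twist} shows that $\tau_\alpha U=\fa_\alpha U$ is an ideal. Now use induction on length.
\end{proof}

\begin{lemma}\label{shorten}
Let $J\subset\Sigma_\lambda$, and let $T$ be a perfect complex with $\Hom(T,T[i])=0$ for $i>0$. Suppose that in positive degrees the cohomology of $T$ and of $T^\vee$ has finite length, with composition factors of the form $L_\alpha$ and $L_\alpha^*$ respectively, $\alpha\in J$. Then a product of functors $\tau_\alpha^{\pm1}$, $\alpha\in J$, takes $T$ to a projective module.
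\end{lemma}

\begin{proof}
By \eqref{twist}, these functors preserve the hypotheses. Let $m,m'\geq0$ be least such that $T$ and $T^\vee$ have no cohomology above degrees $m$ and $m'$ respectively. If $m=m'=0$, then $T$ is a projective module. By left-right symmetry, it suffices to show that if $m>0$ we can lower $m$ without raising $m'$.

Put $N=H^m(T)$, and choose a simple quotient $L_\alpha$ of $N$. We have
\[
H^{m'}(T^\vee)\otimes_HN=\Hom(T,T[m+m'])=0,
\]
so $H^{m'}(T^\vee)\otimes_HL_\alpha=0$. Hence $\RHom(T,L_\alpha)$ lives in degrees less than $m'$. The dual of \eqref{twist} is
\[
\RHom(T,L_\alpha)\otimes L_\alpha^*[-2]\to T^\vee\to(\tau_\alpha T)^\vee,
\]
so $(\tau_\alpha T)^\vee$ lives in degrees at most $m'$. Also $\tau_\alpha T$ lives in degrees at most $m$, with $H^m(\tau_\alpha T)=\fa_\alpha\otimes N$.

Repeat this step as long as the $m$-th cohomology is nonzero. Suppose that the twists applied so far form a reduced word for $u$, with ideal $U$. The $m$-th cohomology is then $U\otimes N$, and any simple quotient $L_\alpha$ of it is a quotient of $U$. By Lemma \ref{ideal}, $s_\alpha u$ is longer than $u$. Since $W(\Phi_\lambda)$ is finite, the process stops.
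\end{proof}

\begin{lemma}\label{onedegree}
Let $T$ be a two-sided tilting complex between $B$ and $B'$, each of which is an algebra $\cO^\mu$ or $H^\mu$. After a shift, $T$ and its inverse have finite dimensional cohomology in all nonzero degrees.
\end{lemma}

\begin{proof}
Let $\mathcal Q,\mathcal Q'$ be the simple Artinian quotient rings of $B,B'$. Each cohomology bimodule $N$ of $T$ is finitely generated on both sides. Its left torsion submodule is finitely generated on the right, so it has a nonzero left annihilator. By (F2) it is finite dimensional. The same holds on the other side, so both torsion submodules equal the largest finite dimensional subbimodule.

Regular elements of $B'$ therefore act injectively, and hence bijectively, on the finite length $\mathcal Q$-module $\mathcal Q\otimes N$. This gives $\mathcal Q\otimes T\cong\mathcal Q\otimes T\otimes\mathcal Q'$, and so
\[
(\mathcal Q\otimes T\otimes\mathcal Q')\otimes_{\mathcal Q'}(\mathcal Q'\otimes T^{-1})\cong\mathcal Q.
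\]
By the K\"unneth formula, the two factors are concentrated in single, opposite degrees.
\end{proof}

Let $\cT_\lambda$ be the thick subcategory generated by $He$. The functor $He\Lo_A-$ identifies the perfect derived category of $A$ with $\cT_\lambda$. We have
\begin{equation}\label{perp}
\cT_\lambda=\{T\text{ perfect}:\ \RHom(T,L_\alpha)=0\text{ for all }\alpha\in J_\lambda\}.
\end{equation}
Indeed, let $T$ lie in the right side. The cone of $He\Lo_AeT\to T$ has cohomology killed by $e$, so there are no nonzero maps from $T$ to it. Thus $T$ is a direct summand of $He\Lo_AeT$. It is therefore a compact object of the localizing subcategory generated by $He$, and lies in $\cT_\lambda$ by \cite{N}. The other inclusion is clear.

\begin{proof}[End of the proofs of Theorems \ref{main} and \ref{gwa}]
Suppose $w\lambda=\lambda'$ and $wJ_\lambda=J_{\lambda'}$. Write $w=w_1u$ with $u\in W(\Phi_\lambda)$ and $w_1\Sigma_\lambda=\Sigma_{\lambda'}$. Then $uJ_\lambda\subset\Sigma_\lambda$. Compose the functor of Lemma \ref{ideal} for $u$ with a standard equivalence inducing $w_1$. The result takes $L_\alpha$ to $L_{w\alpha}$ for all $\alpha\in J_\lambda$. By \eqref{perp} it takes $\cT_\lambda$ onto $\cT_{\lambda'}$, so $\cO^\lambda$ and $\cO^{\lambda'}$ are derived equivalent.

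Conversely, let $T$ be a two-sided tilting complex between $A$ and $A'=\cO^{\lambda'}(\Gamma')$, shifted as in Lemma \ref{onedegree}. Put $\widetilde T=He\Lo_AT$. Then $e\widetilde T=T$ and $\widetilde T^\vee e=T^{-1}$. By (F2), a finitely generated $H$-module $N$ is finite dimensional whenever $eN$ is. So Lemma \ref{shorten} applies with $J=\Sigma_\lambda$, and gives a product $b$ of twists such that $P=b\widetilde T$ is projective.

Since $\End(P)^{op}\cong A'$, the module $P$ is special. By Theorem \ref{special} and Lemma \ref{extend}, there is a Morita equivalence $F$ from $H^\lambda(\Gamma)$ to $H^{\lambda'}(\Gamma')$ with $F(P)\cong H^{\lambda'}e$, compatibly with the right action of $A'$. By Theorem \ref{groupoid} we may take $\Gamma=\Gamma'$, and then $w=[Fb]$ lies in $\We$ and satisfies $w\lambda=\lambda'$.

The functor $Fb$ takes $\cT_\lambda$ onto $\cT_{\lambda'}$, and hence identifies their right orthogonals in the bounded derived categories. These consist of the complexes with cohomology killed by $e$. So $w(\Z J_\lambda)=\Z J_{\lambda'}$. Multiplying $w$ by an element of $W(J_\lambda)$, we get $wJ_\lambda=J_{\lambda'}$. This completes the proof of Theorem \ref{main}.

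In the coordinates \eqref{dict}, the roots of $\Phi_\lambda$ with $\alpha_0=0$ correspond to the pairs $i\neq j$ with $t_i=t_j$. So Theorem \ref{main}(3) becomes Theorem \ref{gwa}(2).
\end{proof}

It remains to describe all derived autoequivalences. By Theorem \ref{groupoid} and Lemma \ref{standard}, $\Pic(H)$ is an extension by $G$ of the stabilizer of $(\lambda,\Sigma_\lambda)$ in $\We$. It acts on the Artin braid group $\Br_\lambda$ of $\Sigma_\lambda$ by permuting the generators. Put $\mathcal B=\Br_\lambda\rtimes\Pic(H)$, and let $\Br_J\subset\Br_\lambda$ be generated by the generators indexed by $J_\lambda$.

\begin{theorem}\label{dpic}
For every $\lambda$,
\[
\DPic(H^\lambda)\cong\Z\times\mathcal B,\qquad\DPic(\cO^\lambda)\cong\Z\times N_{\mathcal B}(\Br_J)/\Br_J,
\]
where $\Z$ is generated by the shift and $N_{\mathcal B}$ denotes the normalizer.
\end{theorem}

\begin{proof}
The braid relations and the identities $F\tau_\alpha F^{-1}=\tau_{[F]\alpha}$ give a homomorphism $\Z\times\mathcal B\to\DPic(H)$. It is surjective by Lemmas \ref{onedegree} and \ref{shorten}, because a two-sided tilting complex that is a projective module is an invertible bimodule.

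Suppose that $bF[k]\cong\mathrm{id}$, with $b\in\Br_\lambda$ and $F\in\Pic(H)$. Pass to the quotient by finite dimensional modules, where $b$ becomes the identity by \eqref{twist}. Projective modules embed fully faithfully in this quotient, since $\Ext^i(L_\alpha,H)=0$ for $i\leq1$. Hence $k=0$ and $F=1$. The $L_\alpha$ form a disjoint union of ADE configurations of $2$-spherical objects, and the braid group of such a configuration acts faithfully \cite[Theorem 3.1]{BT}. So $b=1$.

Let $\mathcal S\subset\mathcal B$ be the stabilizer of $\cT_\lambda$. Restriction, $T\mapsto eTe$, is a homomorphism $\Z\times\mathcal S\to\DPic(A)$. It is surjective by the preceding proof with $A'=A$: the element $(Fb)^{-1}$ found there restricts to the given complex.

The kernel contains $\Br_J$, since $\tau_\alpha(He)=He$ for $\alpha\in J_\lambda$. Conversely, let $bF[k]$ lie in the kernel. Passing to the same quotient, we get $k=0$ and $F(He)\cong He$ as $H$-$A$-bimodules. So $F=1$ by Lemma \ref{extend}, and $b(He)\cong He$. For $T=b(H)$ this gives $eT\cong eH$ and $T^\vee e\cong He$. Thus Lemma \ref{shorten} applies with $J=J_\lambda$, and $b'b\in\Pic(H)$ for some $b'\in\Br_J$. By the first part, $b'b=1$. So the kernel is $\Br_J$, and in particular $\mathcal S$ normalizes $\Br_J$.

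Finally, if $\tau_\alpha T\cong T$, then the bounded complex $\RHom(T,L_\alpha)$ is isomorphic to its own shift, so it vanishes. By \eqref{twist} and \eqref{perp}, $\cT_\lambda$ therefore consists of the objects fixed up to isomorphism by $\Br_J$. Hence the normalizer of $\Br_J$ preserves $\cT_\lambda$, and so equals $\mathcal S$.
\end{proof}

\begin{concludingremark}
The domains Morita equivalent to $\cO^\lambda$ correspond to the orbits of $\Pic(\cO^\lambda)$ on rank one projective generators. Theorem \ref{main} determines this group, and Theorem \ref{special} identifies the orbits that give algebras $\cO^\mu$. We do not parametrize the remaining orbits; for generic parameters in type $A$ this is done in \cite{CEEF}.
\end{concludingremark}

\begin{thebibliography}{HTWZ}

\bibitem[BJ]{BJ} V.~Bavula, D.~Jordan, \emph{Isomorphism problems and groups of automorphisms for generalized Weyl algebras}, Trans. Amer. Math. Soc. 353 (2001), 769--794.

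\bibitem[BT]{BT} C.~Brav, H.~Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. 351 (2011), 1005--1017.

\bibitem[Ca]{Ca} S.~Castellan, \emph{Automorphism groups of deformations and quantizations of Kleinian singularities}, arXiv:2309.17350.

\bibitem[CEEF]{CEEF} X.~Chen, A.~Eshmatov, F.~Eshmatov, V.~Futorny, \emph{Morita classes of cyclic Kleinian deformations via framed quiver varieties}, arXiv:2612.41697.

\bibitem[CBH]{CBH} W.~Crawley-Boevey, M.~Holland, \emph{Noncommutative deformations of Kleinian singularities}, Duke Math. J. 92 (1998), 605--635.

\bibitem[CK]{CK} W.~Crawley-Boevey, Y.~Kimura, \emph{On deformed preprojective algebras}, J. Pure Appl. Algebra 226 (2022); arXiv:2108.00795.

\bibitem[Di]{Di} J.~Dixmier, \emph{Sur les alg\`ebres de Weyl}, Bull. Soc. Math. France 96 (1968), 209--242.

\bibitem[EG]{EG} P.~Etingof, V.~Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002), 243--348.

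\bibitem[HW]{HW} W.~Hara, M.~Wemyss, \emph{Spherical and semibrick classifications}, preprint, 2022.

\bibitem[H1]{H1} T.~Hodges, \emph{Morita equivalence of primitive factors of $U(sl(2))$}, Contemp. Math. 139 (1992), 175--179.

\bibitem[H2]{H2} T.~Hodges, \emph{Noncommutative deformations of type-$A$ Kleinian singularities}, J. Algebra 161 (1993), 271--290.

\bibitem[HTWZ]{HTWZ} H.~Huang, X.~Tang, X.~Wang, J.~J.~Zhang, \emph{Poisson valuations}, preprint, 2023.

\bibitem[LM]{LM} G.~Letzter, L.~Makar-Limanov, \emph{Rings of differential operators over rational affine curves}, Bull. Soc. Math. France 118 (1990), 193--209.

\bibitem[L]{L} P.~Levy, \emph{Isomorphism problems of noncommutative deformations of type $D$ Kleinian singularities}, Trans. Amer. Math. Soc. 361 (2009), 2351--2375.

\bibitem[ML]{ML} L.~Makar-Limanov, \emph{On automorphisms of Weyl algebra}, Bull. Soc. Math. France 112 (1984), 359--363.

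\bibitem[N]{N} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 547--566.

\bibitem[Re]{Re} R.~Rentschler, \emph{Op\'erations du groupe additif sur le plan affine}, C. R. Acad. Sci. Paris 267 (1968), 384--387.

\bibitem[Ri]{Ri} J.~Rickard, \emph{Derived equivalences as derived functors}, J. London Math. Soc. 43 (1991), 37--48.

\bibitem[Sh]{Sh} I.~Shipman, \emph{Generalized Weyl algebras: category $\mathcal O$ and graded Morita equivalence}, arXiv:0904.3743.

\bibitem[S]{S} J.~T.~Stafford, \emph{Endomorphisms of right ideals of the Weyl algebra}, Trans. Amer. Math. Soc. 299 (1987), 623--639.

\bibitem[T1]{T1} A.~Tikaradze, \emph{Morita equivalence of deformations of Kleinian singularities}, arXiv:2204.13647.

\bibitem[T2]{T2} A.~Tikaradze, \emph{Morita equivalence problem for symplectic reflection algebras}, arXiv:2404.03811.

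\bibitem[V]{V} W.~Vasconcelos, \emph{Derivations of commutative noetherian rings}, Math. Z. 112 (1969), 229--233.

\end{thebibliography}

\end{document}
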